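\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}
\allowdisplaybreaks

\def\e{\varepsilon}
\def\s{\sigma}
\def\t{\tau}
\def\G{\Gamma}
\def\la{\lambda}
\def\de{\delta}
\def\ga{\gamma}
\def\ka{\kappa}
\def\cF{\mathcal F}
\def\cP{\mathcal P}
\def\cT{\mathcal T}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\E}{\operatorname{\bf E}}
\renewcommand{\Pr}{\operatorname{\bf Pr}}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\brac}[1]{\left(#1\right)}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\title{Locating the connectivity transition for\\ colorings of sparse random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $H_q$ be the graph on the proper $q$-colorings of $G_{n,m}$, $m=dn/2$, in which two colorings are adjacent if they differ at one vertex. Anastos, Frieze and Pegden showed that w.h.p.\ one component of $H_q$ holds almost all colorings when $d$ is large and $q\geq cd/\log d$, $c>3/2$. We show that for large $q$ this component disappears at $d=d_f(q)-q^{3/4+o(1)}$, where $d_f(q)=q(\log q+\log\log q+1+o(1))$ is the freezing threshold. In particular the critical number of colors is $d/(\log d+1+o(1))$. The giant component therefore survives the reconstruction threshold, but breaks up before colorings freeze.
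\end{abstract}

\section{Introduction}
This paper concerns the set $\Omega_q$ of proper $q$-colorings of $G_{n,m}$, where $m=dn/2$ and $d,q$ are constants. Let $H_q$ be the graph on $\Omega_q$ in which two colorings are adjacent when their Hamming distance is one. A \emph{giant component} of $H_q$ is a component containing a fraction of $\Omega_q$ that tends to one as $n\to\infty$.

Statistical physics predicts two changes in $\Omega_q$ near $d=q\log q$ (see \cite{ZK}). Colorings first split into clusters, at the threshold for reconstruction on trees, and later acquire frozen vertices. Molloy \cite{M} proved that for large $q$ freezing takes place at
$$d_f(q)=(q-1)\la_{q-1},\qquad\text{where}\quad \la_r=\min_{u>0}\frac{u}{(1-e^{-u})^r}.$$
Anastos, Frieze and Pegden \cite{AFP} proved that w.h.p.\ $H_q$ has a giant component if $d$ is large and $q\ge cd/\log d$ with $c>3/2$, and proposed reducing the constant to 1. We prove the following.

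\begin{theorem}\label{main}
Let $0<\e<1/10$ and let $q$ be sufficiently large.
\begin{enumerate}[(a)]
\item If $0<d\le d_f(q)-q^{3/4+\e}$, then w.h.p.\ $H_q$ has a giant component.
\item If $d_f(q)-q^{3/4-\e}\le d\le 2q\log q-10q$, then w.h.p.\ almost all of $\Omega_q$ lies in components of size at most $e^{-n/2}|\Omega_q|$. This remains true if we join all colorings at Hamming distance at most $\xi n$, for some $\xi=\xi(q,\e)>0$.
\end{enumerate}
\end{theorem}

In particular, for large $d$ there is w.h.p.\ a giant component if $q\ge d/(\log d+1-\e)$, and none if $0.51d/\log d\le q\le d/(\log d+1+\e)$.

To compare this with earlier work, write $d=q(\log q+\log\log q+c)$. Theorem \ref{main} puts the transition at $c=1-q^{-1/4+o(1)}$. On trees, Sly \cite{Sly} proved non-reconstruction for $c<1-\log2$, and Sly and Zhang \cite{SZ} proved that reconstruction begins before some constant $c<1$. So the giant component persists into the phase that is called clustered under the reconstruction criterion. Disconnection was known above $(1+\e)q\log q$, by Achlioptas and Coja-Oghlan \cite{AC}, and above $d_f(q)$, by Molloy \cite{M}. For $d\le(1-\e)q\log q$, Hurley and Pirot \cite{HP} showed that vertices can be given any color by local changes in graphs of maximum degree $d$ and large girth. They remark on a giant component in that setting and conjecture one for triangle-free graphs. Galanis and Zhang \cite{GZ} recently gave a sampling algorithm for $q\ge d/\log d$, that is, up to $c=o(1)$.

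The closest results concern random $k$-SAT. On the corresponding scale, Wang, Yin, Yu and Zhang \cite{WYYZ} prove connectivity up to the reconstruction threshold $c\approx0.871$, shattering from $c\approx0.961$, and rigidity from $c=1+o(1)$. Disconnection before freezing thus appears first in their work. For colorings the giant component lasts to $c=1-o(1)$, because whole colors can be freed.

From \cite{AFP} we take the use of the planted model, the degeneracy argument, and the idea of reaching a fixed target through unused colors. The recursion for smallest rearrangements in Section \ref{free} is Semerjian's \cite{Sem}, and the stripping process in Section \ref{trap} is a standard one, close to that of \cite{M}. Our paths use optimal colorings of subgraphs, so we do not obtain an efficient algorithm. We also leave open the factor $q^{o(1)}$, and whether each fixed $q$ has a sharp threshold.

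Here is an informal account of the exponent $3/4$. At $d=d_f-\de q$, changing the color of a typical vertex requires a tree of about $1/\de$ other changes. About $\de^2n$ such trees can be used before they interfere, which is enough to empty $\de^2q$ color classes. A union of $L$ classes can be re-colored with about $L\log q/(2\log L)$ colors, and this is a saving only if $L>q^{1/2}$. So we need $\de^2q>q^{1/2}$, that is, $\de q>q^{3/4}$. Section \ref{free} carries out this strategy, and Section \ref{trap} shows that no other does better.

\section{Planting a Coloring}
The symbols $O,\Omega,\Theta,o$ refer to $q\to\infty$, with $\e$ fixed and $n$ large in terms of $q$. We write $o_n$ for limits as $n\to\infty$, and ignore the rounding of quantities linear in $n$.

In the \emph{planted model} we choose $\s:[n]\to[q]$ uniformly, subject to there being at least $m$ bichromatic pairs, and take $m$ random bichromatic pairs as edges. We use Theorems 1.1 and 1.2 of Bapst, Coja-Oghlan and Efthymiou \cite{BCE} in the following form.

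\begin{theorem}\label{plant}
Let $q\ge3$ and $0<d\le2(q-1)\log(q-1)$. A property of a graph and a coloring that holds w.h.p.\ in the planted model also holds w.h.p.\ for $G_{n,m}$ with a uniformly random $\s\in\Omega_q$. Also, w.h.p.\ $\log|\Omega_q|=n\log q+m\log(1-1/q)+o_n(n)$.
\end{theorem}

Put $N=n/q$ and $V_c=\s^{-1}(c)$. W.h.p.\ every $|V_c|=(1+o_n(1))N$. For a set $X$ of vertices and a set $I$ of colors, write $X_c=X\cap V_c$ and $X_I=\bigcup_{c\in I}X_c$. Given $\la$, let $\G$ contain each bichromatic pair independently with probability $p=\la/N$. We can couple so that w.h.p.\ $\G$ contains the planted graph if $d<(q-1)\la$, and is contained in it if $d>(q-1)\la$.

A \emph{slot} is a pair $(v,c)$ with $c\ne\s(v)$. Its \emph{blockers} are the neighbors of $v$ in $V_c$.

{\bf Local calculations:} The neighborhood of a vertex of $V_i$ converges to the tree $\cT$ whose root has color $i$, and in which each vertex has independently $Po(\la)$ children of every other color. We use two standard facts. First, take a function of the colored ball of bounded radius about a vertex, bounded by a polynomial in the size of the ball. Its average over $V_i$ converges in probability to its expectation in $\cT$. Second, fix a rooted colored tree with $j$ edges. The expected number of its copies at the root of $\cT$ with a given property is at most $\la^j$ times the probability of the property when independent offspring trees are \emph{hung} from its vertices. Equality holds for paths starting at the root. This is the Mecke formula.

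\begin{lemma}\label{calc}
For large $r$ let $\psi(x)=1-(1-x)^{1/r}$ and $g(x)=-\log\psi(x)-\la_r(1-x)$.
\begin{enumerate}[(i)]
\item $g\ge0$ on $(0,1)$, and $g(x_*)=0$ at a point $x_*=(1+o(1))/\la_r$. The number $u=\la_r(1-x_*)$ satisfies $e^u-1=ru$, and $\la_r=u+1+o(1)=\log r+\log\log r+1+o(1)$.
\item $g''(x)=(1+o(1))x^{-2}$ for $0<x=O(1/\la_r)$.
\item $0\le\la_{r'}-\la_r\le2(r'-r)/r$ for $r\le r'\le2r$.
\end{enumerate}
\end{lemma}
\begin{proof}
Substituting $u=-\log\psi(x)$ gives $1-x=(1-e^{-u})^r$. So $g\ge0$, with equality at the minimizer in the definition of $\la_r$. Differentiation shows that the minimizer satisfies $e^u-1=ru$, and (i) follows. For (ii), use $g''=(\psi'/\psi)^2-\psi''/\psi$ and note that $r\psi(x)/x$, $r\psi'(x)$ and $r\psi''(x)$ are all $1+o(1)$. For (iii), the same $u$ gives $\la_{r'}\le\la_r(1+1/(ru))^{r'-r}$.
\end{proof}

\section{Freeing Colors}\label{free}
In this section we prove Theorem \ref{main}(a). Let
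$$J=\lceil q^{1/2+\e}\rceil,\qquad r=q-J-2,\qquad \de=\tfrac12q^{-1/4+\e},\qquad \la=\la_r-\de.$$
By Lemma \ref{calc}(iii), $d<(q-1)\la$. Our first aim is to empty the classes $V_1,\dots,V_J$ of $\G$.

A \emph{plan} for $v$ is a finite subtree rooted at $v$, with a new color $f(u)\notin[J]\cup\set{\s(u)}$ for each of its vertices $u$, such that the blockers of $(u,f(u))$ are exactly the children of $u$ in the plan. Take a vertex of $\cT$ such that it and its parent have colors outside $[J]$. Let $S\le\infty$ be the least size of a plan for it that avoids its parent. Then $S$ is distributed as $1+\min(\Sigma_1,\dots,\Sigma_r)$, where the $\Sigma_i$ are independent copies of a sum $\Sigma$ of $Po(\la)$ independent copies of $S$. Writing $x(s)=\Pr(S\le s)$, we have
\begin{equation}\label{rec}
\psi(x(s))=\Pr(1+\Sigma\le s),\qquad x(0)=0,\qquad x(1)=\frac{1+o(1)}{e\la}.
\end{equation}

\begin{lemma}\label{size}
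$x(s)\ge1-\la^{-2}$ for some $s\le q^{1/4-2\e/3}$.
\end{lemma}
\begin{proof}
Let $s_1=\lfloor q^{1/4-3\e/4}\rfloor$. We first show that $x(s_1)\ge5/\la$. Suppose not, and put $w(s)=\min\set{\la x(s),5}-\la x_*$. This is nondecreasing, with $|w|\le5$ and $|w(1)|\ge1/2$.

For $1\le t\le s_1/(10\la)$ let $M_t$ be an independent variable with $\Pr(M_t\ge s)=e^{-s/t}$ for $s=0,1,\dots$. Put $X=x(M_t)$ and $\mu=\E X=\E e^{-S/t}$. By \eqref{rec},
$$\E\psi(X)=\E e^{-(1+\Sigma)/t}=e^{-1/t-\la(1-\mu)}=\psi(\mu)\,e^{g(\mu)+\de(1-\mu)-1/t}.$$
We have $\Pr(X>5/\la)\le q^{-10}$ and $\mu=\Theta(1/\la)$. Taylor's theorem therefore gives $\E\psi(X)/\psi(\mu)\le1+O(\la\E(X-x_*)^2)+q^{-8}$. Write $\bar w(t)=\E w(M_t)$. Using Lemma \ref{calc}(ii) we get
\begin{equation}\label{star}
\frac\de2+\Omega\brac{\bar w(t)^2}\le\frac1t+O\brac{\frac{\E w(M_t)^2}{\la}}.
\end{equation}

Let $a=1/2-\e/10$, $b=10/\e$ and $s_0=(10/\de)^{1/(2a)}$, and put $\omega(s)=\min\set{s^a,s_0^a(s_0/s)^b}$. Choose an integer $t\ge1$ that maximizes $|w(t)|\omega(t)$. Then $\omega(t)\ge1/10$, so $t=O(s_0^{1+a/b})$. Hence \eqref{star} applies at $t$, $2t$ and $s_0$. Maximality gives
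$$|w(s)|\le|w(t)|\max\set{(t/s)^a,(s/t)^b}\qquad(s\ge1).$$
As $2a<1$, it follows that $1/t\le4w(t)^2t^{2a-1}$ and that $\E w(M_t)^2$ and $\E w(M_{2t})^2$ are $O(w(t)^2)$.

Suppose that $t\to\infty$ along a sequence of values of $q$. Then \eqref{star} shows that $\bar w(t)$ and $\bar w(2t)$ are $o(|w(t)|)$. All terms in
$$\bar w(2t)-\bar w(t)=\sum_{s\ge1}(w(s)-w(s-1))(e^{-s/2t}-e^{-s/t})$$
are nonnegative. So for every fixed $A$ we have $w(s)=(1+o(1))w(t)$ throughout $[t/A,At]$. By Cauchy--Schwarz, $|\bar w(t)-w(t)|\le(o(1)+O(A^{-1/2}))|w(t)|$, which is a contradiction for large $A$. Thus $t=O(1)$. But then $|w(s)|=O(1/\omega(s))$, so $\E w(M_{s_0})^2=O(\de)$, and \eqref{star} fails at $s_0$. This proves that $x(s_1)\ge5/\la$.

Now suppose that $x(s)\ge y/\la$ with $y\ge5$. With probability at least $e^{y-\la}/2$, the sum $\Sigma$ has at most $2\la$ terms and each is at most $s$. Hence
$$x(\lceil3\la\rceil s)\ge1-\exp(-e^y/(6\la))\ge\min\set{1/2,\,2y/\la}.$$
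For $y=\la/2$ the middle expression exceeds $1-\la^{-2}$. So $O(\log\la)$ iterations suffice, and they multiply $s_1$ by $q^{o(1)}$.
\end{proof}

\begin{lemma}\label{empty}
W.h.p.\ there is a path of proper colorings of $\G$ from $\s$, each step assigning a color outside $[J]$, that ends with at most $2JN/\la^2$ vertices colored from $[J]$.
\end{lemma}
\begin{proof}
Let $s$ be least with $x(s)\ge1-\la^{-2}$. Give the slots independent uniform weights in $[0,1]$. The \emph{best} plan for a vertex has least size and, subject to this, least total weight. A \emph{target} is a vertex of $V_{[J]}$ that has a plan of size at most $s$ and whose ball of radius $10s$ is a tree. In $\cT$, a root with color in $[J]$ is a target with probability at least $1-\la^{-2}$.

If $u$ lies in the best plan of a target, then the part of that plan below $u$ is the best plan for $u$. Indeed, assume this for the parent $u'$ of $u$. A better plan for $u$ that contained $u'$ would contain too small a plan for $u'$, and one that avoided $u'$ could be substituted. So the best plans of the targets agree on the new colors $f(u)$.

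A target $v$ is \emph{spoiled} if some $u$ in its best plan is adjacent to some $u'$ in the best plan of a target $v'$, with $f(u)=f(u')$. Re-color the vertices in the best plans of the unspoiled targets, in increasing order of the size of their own best plans. Each moves after its blockers, so the coloring stays proper. It remains to show that the root of $\cT$ is spoiled with probability $o(\la^{-2})$.

Neither of the two plans can use the edge $uu'$, so $v\cdots uu'\cdots v'$ is a path and the plans lie on opposite sides of that edge. For a colored path $\pi=u_0\cdots u_j$ with offspring hung from it, let $P(\pi,c)$ be the probability that the best plan for $u_0$ has size at most $s$ and gives $u_j$ the color $c$. Fix $\s(u_0)\in[J]$. The colors outside $[J]$ are symmetric, so
\begin{equation}\label{sumP}
\sum_\pi\la^{j}P(\pi,c)\le\frac{s}{q-J}.
\end{equation}
Define $P_b(\pi,c)$ in the same way, but allowing only plans that do not give $u_j$ the color $b$. When two paths $\pi,\pi'$ are joined by an edge between their last vertices $u,u'$, the probability that their best plans are as above with $f(u)=f(u')=c$ is at most $P_{\s(u')}(\pi,c)P_{\s(u)}(\pi',c)$.

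We claim that $P_b(\pi,c)\le3\la P(\pi,c)$. The restriction is void if $b\in[J]$ or $b=\s(u_{j-1})$. Otherwise the event defining $P_b$ is independent of the subtrees of the children of $u_j$ with color $b$. Such a child has no plan of size less than $s$ avoiding $u_j$ with probability at least $(1-x(s-1))^{(r+1)/r}\ge\la^{-2}/2$. So a child of this kind exists with probability at least $1/(3\la)$. When it does, no plan of size at most $s$ gives $u_j$ the color $b$. This proves the claim.

Summing over $c$, $\s(v')$, $\pi$ and $\pi'$, and using \eqref{sumP}, the root is spoiled with probability at most $9\la^3s^2J/(q-J)\le q^{-\e/4}$.
\end{proof}

{\bf Finishing the proof of (a):} Call a color \emph{free} if it is currently unused. Let $k=\lceil20J/\la\rceil$. The probability that some set of $x\le2JN/\la^2$ vertices of $V_{[J]}$ spans at least $kx/2$ edges is at most
$$\sum_x\binom{|V_{[J]}|}{x}\brac{\frac{e\la^2x}{20JN}}^{kx/2}=o_n(1).$$
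So the vertices left in colors $[J]$ by Lemma \ref{empty} induce a $(k-1)$-degenerate graph. The colorings of such a graph with at least $k+1$ available colors are connected by single-vertex changes (\cite[Lemma 2]{DFFV}; see also \cite{AFP}). We can therefore move these vertices into the colors $[k]$, using only colors in $[J]$. This frees $J-k=(1-o(1))J$ colors.

Let $X$ be a set determined by $\s$, of size $(1+o_n(1))xN$ with $x\ge\e J$. Then $\G[X]$ is contained in a copy of $G_{|X|,p}$. {\L}uczak \cite{L} proved that a binomial random graph of large constant average degree $\Delta$ has chromatic number $(1+o(1))\Delta/(2\log\Delta)$ w.h.p. Hence w.h.p.
\begin{equation}\label{chi}
\chi(\G[X])\le(1+o(1))\frac{x\log q}{2\log x}.
\end{equation}
Any set can be moved, one vertex at a time, to a proper coloring of it by free colors. We do this in four stages, applying \eqref{chi} to a bounded number of sets.

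\begin{enumerate}
\item Let $F=\lceil\e J\rceil$. By \eqref{chi}, $V_{[J+F]}$ needs at most $(1+o(1))(1+\e)J/(1+2\e)\le J-k$ colors. Move it to the free colors in $[J]$. Then undo, in reverse order, the steps of Lemma \ref{empty} at vertices outside $V_{[J+F]}$. These steps involve no color of $[J]$, so they are valid. The coloring now equals $\s$ outside $V_{[J+F]}$, and $F$ colors are free.
\item A union of $F$ classes needs at most $(1-\e)F$ colors. Move the next $F$ classes to free colors, gaining at least $\e F$ free colors. Repeat until between $q/20$ and $q/10$ classes have moved. At least $\e q/25$ colors are then free.
\item Split $[n]$ into its first and second halves $P_1,P_2$. Group the remaining classes into blocks of between $\e q/100$ and $\e q/25$ classes. A block of $b$ classes meets each half in a set that needs at most $0.3b$ colors. Block by block, move these two sets to disjoint sets of free colors. The number of free colors increases each time. At the end the vertices of Stages 1 and 2 use at most $0.1q$ colors, and the rest of each half uses at most $0.3q$ colors of its own.
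\item Let $G\subseteq\G$ be the planted graph. All the moves so far are valid in $G$. Let $\t_G$ be the lexicographically first proper coloring of $G$ that uses disjoint sets of at most $0.3q$ colors on $P_1$ and $P_2$. It exists by \eqref{chi}. At least $0.3q$ colors are free, so we can move $P_1$ to its classes under $\t_G$. Again at least $0.3q$ colors are free, and we do the same for $P_2$. With a free color we can interchange any two colors, and so we reach $\t_G$ itself.
\end{enumerate}
The coloring $\t_G$ depends only on $G$. By Theorem \ref{plant}, w.h.p.\ a uniformly random coloring of $G_{n,m}$ lies in its component. This proves Theorem \ref{main}(a).\qed

\section{Trapping the Planted Coloring}\label{trap}
We now prove Theorem \ref{main}(b). Let $\eta=\e/10$ and $\theta=\eta/10$, and reset the parameters to
$$\de=q^{-1/4-3\eta},\quad \la=\la_{q-2}-\de,\quad \ga=q^{-1/2-\eta},\quad \ell=\lceil q^{1/8+\eta}\rceil,\quad h=\lceil q^{1/8+\eta/2}\rceil.$$
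Then $d>(q-1)\la$. Adding edges only removes colorings, so it is enough to bound the component of $\s$ for $\G$. We write $a\simeq b$ for $a=(1+o(1/\ell))b$. Note that $\sqrt\de=o(1/\ell)$.

\subsection{The core}
Let $W_0=\emptyset$, and let $W_{t+1}$ be the set of vertices with a slot whose blockers all lie in $W_t$. These sets increase. We will stop the process where it is slowest.

For a non-root vertex of $\cT$, let $x_t$ be the probability that it is reached by time $t$ when no vertex may use its parent's color. Then $x_0=0$ and $x_{t+1}=\phi(x_t)$, where $\phi(x)=1-(1-e^{-\la(1-x)})^{q-2}$. The root lies in $W_t$ with probability $\tilde x_t=1-(1-e^{-\la(1-x_{t-1})})^{q-1}$.

Apply Lemma \ref{calc} with $r=q-2$. We have $\psi(\phi(x))=\psi(x)e^{g(x)+\de(1-x)}$, and $\psi(x)/x$ is increasing, so $x<\phi(x)\le xe^{g(x)+\de}$ for $0<x<1$. Thus there is a first time $T$ with $x_T\ge x_*$. Also $\phi(x)-x=O(\de/\la)$ for $|x-x_*|\le\sqrt\de/\la$. Since $\phi$ is increasing, the sequence spends $\Omega(\de^{-1/2})$ steps in this interval before time $T$. Put $\ka=\la(1-x_T)$. It follows that $\la(1-x_t)$ and $\la(1-\tilde x_t)$ are $\ka+o(1/\ell)$ for $T-\ell\le t\le T$, and that
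\begin{equation}\label{crit}
q\ka e^{-\ka}\simeq1,\qquad \la(1-e^{-\ka})^q\simeq\ka,\qquad \tilde x_{T+1}-x_{T-1}=O(\de/\la).
\end{equation}

Let $U=W_T$, and call $K=[n]\setminus U$ the \emph{core}. We need the following terms, in which $k=k(\eta)\ge10$ is a constant to be fixed later.
\begin{itemize}
\item A slot is \emph{open} if it has no core blocker. A \emph{seed} is a core vertex with an open slot.
\item A slot of a core vertex $v$ is \emph{light} if it has at most $k$ core blockers. There is then a \emph{light arc} from $v$ to each of them. The slot and its arc are \emph{unary} if there is exactly one, and other light arcs are \emph{branching}. Let $R(v)$ be the set of vertices reachable from $v$ along light arcs of which at most $k$ are branching.
\item A core vertex $v$ is \emph{small} if $|R(v)|\le\la^{C_1}$, for a constant $C_1=C_1(k)$. Given a set $I$ of colors, a small $v\in K_I$ is \emph{typical} if $R(v)$ contains no seed, no directed cycle of light arcs (even of length two) and no other vertex of $K_I$, and is disjoint from $R(v')$ for all other small $v'\in K_I$.
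\item A vertex $u\in U$ is \emph{forced} if it has exactly one open slot, $(u,f(u))$. A \emph{chain} is a sequence of forced vertices, each after the first being a blocker of the open slot of its predecessor. The time of entry into the sets $W_t$ decreases along a chain, so chains are paths.
\end{itemize}

\begin{lemma}\label{local}
For suitable constants $C_1,C$ and some $\xi>0$ with $\xi n\le N/\la^2$, the following hold w.h.p.
\begin{enumerate}[(i)]
\item For each $c$, $p|K_c|=\ka+o(1/\ell)$, $|U_c|\le2N/\la$, and $K_c$ has at most $\de|K_c|$ seeds. For $a\ne c$, at most $N/\sqrt q$ slots $(v,c)$ with $v\in V_a$ have fewer than two core blockers.
\item All but $n/q$ vertices $u$ have at most $\la^2$ neighbors in each class, and at most $\la^2$ neighbors $v$ for which $(v,\s(u))$ has fewer than two core blockers.
\item For $t\le\ell$ there are at most $2n$ paths of $t$ unary arcs. For each set of at most $q/100$ colors, at most $2n5^{-t}$ of these paths have at least $t/2$ arcs ending in those classes.
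\item For each set $I$ of at most $\sqrt q$ colors, at most $|I|N/\la^3$ vertices of $K_I$ are not typical. The sets $R(v)$ of the typical vertices together contain at most $q^{-1/3}N$ vertices of each class outside $I$.
\item There is a family $\cP$ of chains with at most $h$ vertices, determined by $U$, the open slots and their blockers, such that at least $hN/(2\la)$ of them start in each class. Each vertex is the first vertex of at most $Ch^2$ of them, is the last of at most $Ch^2$, and lies on at most $C^2h^4$. No two have the same first and last vertices.
\item Independent sets have at most $3N$ vertices. An edge joins any two sets of $N/20$ vertices lying in two different classes. Any $\xi n$ vertices have at most $\ga n$ neighbors.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (vi) is a routine union bound. For the others we calculate in $\cT$.

Hang offspring from a fixed colored tree. The event that a hung child lies in $W_t$ is sandwiched between two events that depend only on its own subtree and have probabilities $x_t$ and $\tilde x_t$. So for $T-\ell\le t\le T$, the number of hung children in a given slot that lie outside $W_t$ is sandwiched between Poisson variables of mean $\ka+o(1/\ell)$. These bounds are independent for different slots. In particular, the number is zero with probability $\simeq e^{-\ka}$, and it is nonzero for each of $q-O(1)$ given slots with probability $\simeq\ka/\la$. Together with \eqref{crit} this gives (i). It also gives (ii), as the counts there are dominated by $Po(2\la)$.

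(iii) Each step of the path has at most $q$ choices of color and a factor $\la$ for the edge. It has a factor $e^{-\ka}$ because the slot has no other core blocker, and a factor $\ka/\la$ because the other slots of the new vertex have blockers outside $W_{T-1}$. The product is $\simeq1$. The condition on colors costs a factor $2^t100^{-t/2}$.

(iv) A child of a core vertex is in the core exactly when it is not reached by time $T$ in the process defining $x_T$. So the component in $K$ of a core root is a Galton--Watson tree. For each color other than its own and its parent's, a vertex independently has $Po(\ka)$ core children, conditioned on an event of probability $1-O(1/q)$. The number of unary arcs to its children is thus binomial with mean $\simeq1$, and the expected number of branching arcs is $O(\la^k)$. By the usual estimate for a near-critical process, the unary tree below a vertex has more than $t\le\ell$ vertices with probability $O(t^{-1/2})$. Hence, with probability $1-O(\la^{-4})$, the unary trees below $j=\la^{O(1)}$ vertices have at most $j^3\la^8$ vertices in all and emit at most $j^3\la^{k+12}$ branching arcs. Applying this $k+1$ times, a core root is small with probability $1-O(\la^{-4})$.

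Now count paths from the root with at most $2\la^{C_1}$ edges that follow light arcs first forwards and then backwards, using at most $2k$ branching arcs. As in (iii), a unary arc has weight $\simeq1$ and a branching arc has weight $O(\la^k)$, so the expected number is $q^{o(1)}$. Prescribing the last color costs a factor $q^{-1+o(1)}$, and so does asking that the last edge be a light arc in both directions. A seed at the end of a forward path has an open slot with a child in $W_T\setminus W_{T-1}$, which costs a factor $O(\de)$. So the root is small but not typical with probability at most $q^{o(1)}(\de+|I|/q)$. The bound for a single class follows from the same count.

(v) A path $u_1\cdots u_j$ with $j\le h$ is a chain if each $u_i$ has all its hung children of color $f(u_i)$ in $W_{T-h}$, and has a hung core child in every other slot. Here $f(u_i)=\s(u_{i+1})$ for $i<j$, and we take $f(u_i)\neq\s(u_{i-1})$. There are $(1-o(1))q^j$ choices of colors, so the expected number of chains with $j$ vertices starting at the root is at least
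$$(1-o(1))q^j\la^{j-1}(e^{-\ka}\ka/\la)^j=(1-o(1))/\la.$$
Consider next a chain from the root together with a second chain, of at most $2h$ vertices, with the same first vertex or the same last vertex. Their union has $O(h^3)$ possible shapes. A shape with $j$ vertices has at most $q^j$ choices of the colors $\s$ and $f$, so the corresponding upper bound gives it expectation $O(1/\la)$.

Discard each chain that shares its first vertex, or its last, with more than $Ch^2$ chains of at most $2h$ vertices. This loses $O(h/(C\la))$ chains per vertex in expectation. If a remaining chain passes through $u$, then by concatenation at most $Ch^2$ chains of at most $h$ vertices start at $u$, and at most $Ch^2$ end there. Finally, discard the $o_n(n)$ chains that share both ends with another.
\end{proof}

{\bf Exposing the core:} Let $\cF$ record $\s$, $U$, the open slots and their blockers. This exposes each pair $vw$ for which $(v,\s(w))$ is open. Any graph that agrees with $\cF$, and in which all other slots have a blocker in $K$, has the same sets $W_0,\dots,W_T$. So given $\cF$, the unexposed pairs have the product law $\Pr_0$, conditioned on the increasing event that every non-open slot has a core blocker. We will sometimes expose more, always leaving an increasing condition. By Harris's inequality, a decreasing event is then at most as likely as under $\Pr_0$. We always assume that the exposed information is consistent with Lemma \ref{local}.

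\begin{lemma}\label{compare}
Condition on $\cF$, and possibly on the status of further pairs. Suppose that each non-open slot $(v,c)$ with no exposed core blocker has at least $|K_c|-N/\sqrt q$ unexposed pairs into $K_c$. Then $a$ given unexposed pairs are edges, and $b$ others are non-edges, with probability at most $((1+1/q)p)^a(1-p)^b$.
\end{lemma}
\begin{proof}
Let $\mathcal E$ be this event and $\mathcal I$ the conditioning event. Let $\mathcal I'$ be the part of $\mathcal I$ that concerns slots containing none of the $a$ pairs. Harris's inequality gives $\Pr_0(\mathcal E\cap\mathcal I')\le\Pr_0(\mathcal E)\Pr_0(\mathcal I')$ and $\Pr_0(\mathcal I)\ge(1-2e^{-\ka})^{2a}\Pr_0(\mathcal I')$. Now use $e^{-\ka}=o(1/q)$.
\end{proof}

By Lemma \ref{local}(i), the hypothesis holds when we condition on $\cF$ alone.

\begin{lemma}\label{expand}
W.h.p., for every $c$ and every $X\subseteq K_c$ with $|X|\le2N/\la^2$, at most $10|X|/k$ core vertices have a non-light slot whose core blockers all lie in $X$.
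\end{lemma}
\begin{proof}
We may assume that $x=|X|>k$. With $j=\lceil10x/k\rceil$, Lemma \ref{compare} bounds the failure probability for given $c,x$ by
$$\binom Nx\binom nj\brac{\frac{2e^{-\ka}(2px)^k}{k!}}^j\le\brac{\frac{eN}x}^x\brac{\frac xN}^{(k/2-1)j}\le\brac{\frac{ex^3}{N^3}}^x.$$
The sum over $c$ and $x$ is $o_n(1)$.
\end{proof}

\subsection{Colorings close to $\s$}
For a proper coloring $\t$ let $Y=\set{v\in K:\t(v)\ne\s(v)}$. Let $D$ be the digraph on $K$ with an arc from $v\in Y$ to each core blocker of $(v,\t(v))$. Both ends of every arc lie in $Y$. Let $\cl(A)$ be the set of vertices reachable from $A$ in $D$, including $A$ itself.

Call $\t$ \emph{aligned} if no color $c\ne i$ is given to more than $0.9N$ vertices of any $K_i$. For $j=1,2$, call $\t$ \emph{$j$-close} if it is aligned and
\begin{align}
&\sum_{c:\,|Y_c|>jN/\la^2}|Y_c|\le j\ga n,\label{C1}\\
&|\cl(A)|\le j^2\ell\ga n\quad\text{for all $A\subseteq K$ with $|A|\le\ga n$.}\label{C2}
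\end{align}
We will show that w.h.p.\ every 2-close coloring is 1-close. This gap is what traps $\s$.

A \emph{certificate} for $A\subseteq K$ consists of sets $S\subseteq Z\subseteq K$ and a slot $(v,c(v))$ for each $v\in Z\setminus S$, with the following properties. We call the vertices of $S$ \emph{terminals}.
\begin{itemize}
\item $Z$ is the set reached from $A$ by repeatedly passing from a non-terminal to the core blockers of its slot.
\item $|Z|\le4\ell(|A|+\ga n)$, $|S|\le6\ga n/\theta$, and $|Z_{c(v)}|\le\theta N$ for all $v\in Z\setminus S$.
\item For all $a,c$, at most $N/\sqrt q$ of the chosen slots $(v,c)$ with $v\in V_a$ are unary.
\end{itemize}
The existence of a certificate depends only on $\cF$ and $\G[K]$. If $\t$ is 2-close, then every $A\subseteq Y$ has one. To see this, call $c$ \emph{dense} if $|Y_c|>\theta N$, take $c(v)=\t(v)$, and stop at the vertices $v$ with $\t(v)$ dense. The required bounds follow from \eqref{C1}, \eqref{C2} and Lemma \ref{local}(i),(vi).

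Breadth-first search from $A$, in a fixed order, gives a plane forest on $Z$ with roots $A$. A non-terminal is \emph{marked} if it is a leaf or if its slot has a core blocker that is not its child. It is \emph{plain} if it is unmarked and has exactly one child.

\begin{lemma}\label{cert}
Fix $A\subseteq K$ with $|A|\le\la^5\ga n$, containing $a$ seeds. Given $\cF$, the probability that $A$ has a certificate with $j$ marked vertices is at most
$$q^{O(\ga n)+a}\,\ell^{-|A|}\,q^{-\eta j/2},$$
where the implied constant does not depend on $k$.
\end{lemma}
\begin{proof}
Fix $z=|Z|$, which is at most $\de n$, and fix the numbers $L$ of leaves and $j_1$ of marked non-leaves. There are only polynomially many choices. We have $|A|\le L$ and $L+j_1\le j+|S|$.

\emph{The shape.} Suppressing the vertices with one child leaves a plane forest with at most $2L-|A|$ vertices. Since $\binom zi\le\ell^ie^{z/\ell}$ for all $i$, there are at most $16^L\ell^{2L-|A|}e^{z/\ell}$ shapes. There are at most $\ell^{j_1}e^{z/\ell}$ ways to place the marked non-leaves, and $3^L$ ways to say which leaves are terminals and which use an open slot. For every marked $v$ with a non-open slot, choose a core blocker $o(v)$ that is not a child of $v$. It precedes the children of $v$ in the search.

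\emph{The non-edges.} For plain $v$ we use the unexposed pairs from $v$ to $K_{c(v)}$, except for the pair to its child and the pairs to plain vertices $w$ with $c(w)=\s(v)$. For any other non-terminal with a non-open slot, we use the unexposed pairs to $K_{c(v)}\setminus Z$. All these pairs are distinct non-edges. In Lemma \ref{compare} they give a factor $\simeq e^{-\ka}$ in the first case. In the second case, which occurs at most $j+L$ times, they give at most $2e^{-\ka+\theta\la}$.

\emph{The edges.} Label the non-roots in search order. The first child of $v$ has $|K|$ possible labels. With its edge and the factor $e^{-\ka}$ of $v$, it contributes $\simeq q\ka e^{-\ka}\simeq1$. Each of the fewer than $L$ later children lies in a known class and contributes at most $\la$.

Each marked vertex $v$ now gives a further factor $O(\de\la)$. If its slot is open then it is a seed, and its label is restricted to a $\de$ fraction of the choices. This fails only for roots, and we allow $q^a$ for those. Otherwise the position of $o(v)$ and the edge to it contribute $O(zp)=O(\de\la q)$. The same bound holds if this edge has already been counted, as the forest edge into $v$ or the edge chosen for $o(v)$, because it is then specified at a cost of $O(1)$ per marked vertex. We recover a factor $O(1/q)$ in each case: a leaf has its factor $e^{-\ka}$ unused, and the first child of a non-leaf must lie in the class of $o(v)$.

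Finally $z/\ell\le4(L+\ga n)$, $|S|=O(\ga n)$ and $e^\la=q^{1+o(1)}$. So the total is at most
$$q^{O(\ga n)+a}\,\ell^{-|A|}\brac{\ell^2\de\,q^{2\theta+o(1)}}^j,$$
and $\ell^2\de=(1+o(1))q^{-\eta}$.
\end{proof}

\begin{lemma}\label{thin}
There is $C_2=C_2(\eta)\ge1$ such that w.h.p.\ the following holds for every 2-close $\t$ and every $A\subseteq Y$ with $|A|\le2\ga n$. Some superset of $\cl(A)$ can be partitioned into at most $C_2\ga n$ paths of unary arcs of $D$. At most $C_2\ga n$ vertices of $\cl(A)$ have out-degree at least two, and $A$ has at most $C_2\ga n$ out-neighbors.
\end{lemma}
\begin{proof}
There are $q^{O(\ga n)}$ sets of at most $4\ga n$ vertices. By Lemma \ref{cert}, w.h.p.\ all their certificates have $O(\ga n)$ marked vertices. These certificates then have $O(\ga n)$ leaves and $O(\ga n)$ non-plain vertices.

Let $A'$ be the union of $A$ and the sets $Y_c$ with $c$ dense, and take the certificate for $A'$ given by $\t$. The out-neighbors of terminals lie in $A'$, so $Z\supseteq\cl(A)$. Joining each plain vertex to its child partitions $Z$ into paths, one for each non-plain vertex. Vertices of out-degree at least two are not plain. Each out-neighbor of $A$ is a root or a child of a root, and the children of roots are at most as numerous as the leaves.
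\end{proof}

We now fix $k$ so large that $\beta=12C_2/k\le\eta/10$. The next lemma is where we use $\ga q<q^{1/2}$.

\begin{lemma}\label{first}
W.h.p.\ every 2-close coloring satisfies \eqref{C1} with $j=1$.
\end{lemma}
\begin{proof}
Suppose that $\t$ does not. Then we can choose a set $I$ of colors with
$$\set{c:|Y_c|>2N/\la^2}\subseteq I\subseteq\set{c:|Y_c|>N/\la^2},\qquad \ga n\le|Y_I|\le2\ga n.$$
Thus $|I|N\le2\la^2\ga n$ and $|I|\le q^{1/2-\eta+o(1)}$.

Call $v\in Y$ \emph{heavy} if $(v,\t(v))$ is not light. Let $Q$ be a set of at most $\ga n$ heavy vertices with $\t$-colors outside $I$. Apply Lemma \ref{expand} to the out-neighbors of $Q$ in each class. With Lemma \ref{thin} this gives $|Q|\le10C_2\ga n/k<\ga n$. So the same bound holds for the total number of such vertices.

From a typical $v\in Y_I$, follow arcs of $D$ until we reach a heavy vertex or have used $k$ branching arcs. One of these happens, since $R(v)$ has no seed and no directed cycle. The sets $R(v)$ are disjoint, so by Lemma \ref{thin} we use $k$ branching arcs for at most $C_2\ga n/k$ vertices $v$. For the others, let $\rho(v)$ be the heavy vertex reached. For typical $v\in K_I\setminus Y$ put $\rho(v)=v$. Let $B$ be the set of $v$ for which $\rho(v)$ is defined and $\t(\rho(v))\in I$. By Lemma \ref{local}(iv), $|K_I\setminus B|\le\beta\ga n$.

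Let $N'=\max_i|K_i|$. Then $pN'=(1+o(1))\log q$, and every $|K_i|=N'-o_n(n)$, which we absorb into the slack in $\beta$. If $\rho(v)=v$, let $n(v)$ count the $v'\in B$ with $\rho(v')=v'$ that agree with $v$ under both $\s$ and $\t$. Otherwise let $n(v)=0$. Let $b_1$ be the number of $v\in B\cap Y$ with $n(v)\ge\eta N'$, and let $b_2$ be the number of other vertices in $B\cap Y$. Then $(1-\beta)\ga n\le b_1+b_2\le2\ga n$.

Expose $\cF$, the light slots and their core blockers. This determines the sets $R(v)$. We take a union bound over the data $I$, $B$, $\rho$ and $\t\circ\rho$. The set $B$, the set $B\cap Y$ and its division into two kinds can be chosen in $\la^{O(\ga n)}$ ways. Each class has at most $1/\eta$ colors that occur on vertices of the first kind. A vertex of the second kind has at most $\la^{C_1}$ choices for $\rho(v)$ and $|I|$ for its color. So the number of choices, given $b_1,b_2$, is at most $q^{(1/2-\eta)b_2+o(\ga n)}$.

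The vertices of $\rho(B)$ use $|I|$ colors. So the number of ordered pairs of them with equal $\t$-color is at least $|B|^2/|I|\ge N'(|B|-\beta\ga n)$. Of these, $\sum_{v\in B}n(v)$ lie within a class $K_i$ with $i\in I$. Each $\rho(v)$ is reached with fewer than $k$ branching arcs, so it has at most $\la^{C_1}$ light slots, none with color in $I$. By Lemma \ref{local}(iv), the pairs that are exposed or lie within some other class therefore number at most $3|B|\la^{C_1}q^{-1/3}N=o(\ga nN)$. Alignment gives $n(v)\le0.9N$ for $v\in B\cap Y$. Hence at least
$$\tfrac12N'\brac{b_1/20+(1-\eta)b_2-2\beta\ga n}$$
unexposed bichromatic pairs must be non-edges. By Harris's inequality, the union bound for given $b_1,b_2$ is at most
$$q^{-b_1/40-\eta b_2/2+\beta\ga n+o(\ga n)}\le q^{-\eta\ga n/4}.\qedhere$$
\end{proof}

It remains to improve \eqref{C2}. The idea is that long paths in $D$ force so many changes in $U$ that two of them collide.

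\begin{lemma}\label{second}
W.h.p.\ every 2-close coloring satisfies \eqref{C2} with $j=1$.
\end{lemma}
\begin{proof}
Let $t=\lfloor\ell/(4C_2)\rfloor$. A \emph{system} is a set of $\ga n$ disjoint paths of $t$ unary arcs, and its slots are the slots of these arcs. By Lemma \ref{local}(iii) there are at most $q^{\ga n}$ systems. Moreover, outside any $q/100$ colors, every system has at least $t\ga n/3$ slots. If $\t$ is 2-close and $|\cl(A)|>\ell\ga n$ for some $|A|\le\ga n$, then $|\cl(A\cap Y)|\ge(\ell-1)\ga n$. Cutting up the paths of Lemma \ref{thin}, we find a system all of whose slots are used by $\t$.

A \emph{knot} of a system is a pair of chains in $\cP$, each starting at a blocker of a slot of the system, whose last vertices are adjacent and have the same value of $f$. An \emph{escape} is a vertex $u\in U$ such that $\t(u)\neq\s(u)$ and $(u,\t(u))$ is not open. If $\t$ uses the slots of a system, then every knot contains an escape. Otherwise each vertex on the two chains would in turn have to take its color $f$, and $\t$ would not be proper. Let $M=\la^3\ga n$.

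\medskip
{\bf There are many knots:} We claim that w.h.p., for every system and every set $Q$ of at most $M$ vertices, some knot avoids $Q$. Expose $\cF$ and $\G[K]$, and fix the system and $Q$. The event is increasing, so we may work under $\Pr_0$.

We grow a set $X$ of last vertices of chains until $|X|\ge\nu n$, where $\nu=\ga\ell h/\la$. A chain of $\cP$ is \emph{alive} if it avoids $Q$ and its last vertex is not in $X$. While $|X|<\nu n$, at most $C^2h^4M+Ch^2\nu n=o(hn/\la)$ chains are not alive. So for all but $q/100$ colors $c$, at least $hN/(4\la)$ alive chains start in $V_c$. For $t\ga n/3$ steps we can therefore choose a new slot $(v,c)$ of the system with such a color. Examine the unexposed pairs from $v$ to $U_c$. If exactly one of them, $vu$, is an edge, add to $X$ the last vertices of the alive chains that start at $u$.

At most $Ch^2N/\sqrt q$ chains start at vertices of $U_c$ whose pair with $v$ was already exposed. Each other vertex is selected with probability at least $p(1-p)^{|U_c|}\ge p/10$. So each step increases $|X|$ by at most $Ch^2$, and by $\Omega(h)$ in conditional expectation. By the Chernoff bound for adapted sums, $|X|$ reaches $\nu n$ except with probability $\exp(-\Omega(\ga n\ell/h))$.

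By Lemma \ref{local}(i), and since $\nu\gg q^{-1/2}$, the set $X$ then contains at least $\nu^2nN/3$ pairs with the same value of $f$ and different values of $\s$. These pairs are unexposed, because the only open slot of each end has the common color $f$. An edge on any of them gives a knot. There is no such edge with probability at most $\exp(-\la\nu^2n/3)$, and $\nu^2\ge\ga q^{2\eta}/\la^2$. The total failure probability is thus at most $\exp(-q^{\eta/3}\ga n)$. There are at most $\exp(\la^5\ga n)$ choices of the system and $Q$, so the claim follows.

\medskip
{\bf There are too few escapes:} Expose $\cF$, $\G[K]$, $\G[U]$ and all pairs in unary slots. This determines the systems and their knots. Lemma \ref{compare} still applies, by Lemma \ref{local}(i). Order the knots of each system, and suppose that a 2-close $\t$ uses the slots of some system. For $i=1,\dots,M$, let $u_i$ be an escape on the first knot that avoids $u_1,\dots,u_{i-1}$. Given the system, there are at most $(2h)^M$ possible sequences.

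Discard the $u_i$ that are exceptional in Lemma \ref{local}(ii), and those whose $\t$-color $c$ has $|Y_c|>2N/\la^2$. By \eqref{C1} and Lemma \ref{local}(vi) we can keep $M'=M-4\la^2\ga n$ of the vertices. There are at most $2^M$ choices for these, and we renumber them. Let $B_i$ be the set of core blockers of $(u_i,\t(u_i))$ that are joined to $u_i$ by unexposed pairs. Then $|B_i|\le\la^2$. The union $B$ of the $B_i$ lies in $Y$, has at most $\la^5\ga n$ vertices, and has at most $2N/\la^2$ in each class. Let $B^\circ$ be $B$ with its seeds removed. It has a certificate.

If $B_i\ne\emptyset$, it determines $\t(u_i)$. If $B_i=\emptyset$, then $u_i$ has an exposed core neighbor in the class $\t(u_i)$, which leaves at most $\la^2$ choices for that color. By Lemma \ref{compare}, the conditional probability of given sets $B_i$ is at most $\prod_i\omega(B_i)$, where
$$\omega(B_i)=2e^{-\ka}(2p)^{|B_i|}\quad(B_i\ne\emptyset),\qquad\omega(\emptyset)=2\la^2e^{-\ka}.$$
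This bound does not depend on the system or on the $u_i$. Given only $\cF$, Lemma \ref{cert} shows that a fixed $B^\circ$ has a certificate with probability at most $q^{O(\ga n)}\ell^{-|B^\circ|}$.

We sum $\ell^{-|B^\circ|}\prod_i\omega(B_i)$ over the sets $B_i$ one at a time. If the earlier sets have union $B'$, the next one contributes at most
$$2e^{-\ka}\Big(\la^2+\sum_c\big(e^{2p(|B'_c|+\de N+N/\ell)}-1\big)\Big)\le2e^{-\ka}\Big(\la^2+4p\big(|B'|+\de n+n/\ell\big)\Big)=O(1/\ell).$$
So, on the events already shown to hold w.h.p., the probability that $\t$ exists is at most
$$q^{O(\ga n)}(4h)^M\,O(1/\ell)^{M'}\le q^{O(\la^2\ga n)}\,O(q^{-\eta/2})^{\la^3\ga n}=o_n(1).\qedhere$$
\end{proof}

{\bf Finishing the proof of (b):} Let $\t$ be 1-close, and let $\t'$ be a proper coloring within Hamming distance $\xi n$ of it. We show that some permutation of the colors makes $\t'$ 2-close, and hence 1-close by Lemmas \ref{first} and \ref{second}.

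Define $Y'$ from $\t'$. Since $\xi n\le N/\la^2$, the classes with $|Y'_c|>2N/\la^2$ contain at most $1.1\ga n$ vertices of $Y'$. Let $I=\set{c:|Y'_c|>0.9N}$, so that $|K_I|\le2\ga n$. Consider the pairs $(i,c)$ such that $\t'$ gives the color $c$ to more than $0.9N$ vertices of $K_i$. By Lemma \ref{local}(vi) they form a partial matching, and those with $i\ne c$ have $i,c\in I$. So permuting the colors in $I$ gives an aligned coloring $\t''$.

The permutation changes $Y'$ only within $K_I$, so $\t''$ satisfies \eqref{C1} with $j=2$. An arc for $\t''$ that is not an arc for $\t$ ends either in $K_I$ or at a neighbor of a vertex where $\t$ and $\t'$ differ. There are at most $3\ga n$ such ends. Adding them to $A$ and applying \eqref{C2} for $\t$ four times gives \eqref{C2} for $\t''$ with $j=2$.

The coloring $\s$ is 1-close. By induction, every coloring reachable from it in steps of size at most $\xi n$ is a permutation of a 1-close coloring. A 1-close coloring differs from $\s$ on at most $|U|+\ga n+n/\la^2\le3n/\la$ vertices. Since $\la>\log q$, the component of $\s$ has size at most
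$$q!\sum_{i\le3n/\la}\binom niq^i\le e^{4n}.$$
This holds w.h.p.\ for $\G$, and so for the planted graph. By Theorem \ref{plant} it holds w.h.p.\ for a uniformly random coloring of $G_{n,m}$. The same theorem gives $|\Omega_q|\ge e^{9n/2}$ w.h.p.\ when $d\le2q\log q-10q$. This proves Theorem \ref{main}(b).\qed

\end{document}
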